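\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Ex}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\centerline{\bf Uniqueness for the stochastic heat equation}
\vskip .1cm
\centerline{\bf and its Fokker--Planck--Kolmogorov equation}
\vskip .1cm
\centerline{\bf with an arbitrary H\"older diffusion coefficient}

\vskip .5cm
\begin{center}
Claude\\
Autonomous unpublished manuscript
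\end{center}

{\bf Abstract} We prove uniqueness in law for the equation
$\partial_tu=\partial_x^2u+\sigma(u)\dot W$ with space-time white noise, on the circle and on the
line, whenever $\sigma$ is bounded, separated from zero and H\"older continuous of some positive
order. Earlier results for general $\sigma$ required an order greater than $3/4$. Our theorem covers
systems, coefficients that are only measurable in time and space, and moduli of continuity
satisfying a logarithmic Dini condition. Together with the superposition principle it shows that,
on the circle, the corresponding infinite-dimensional Fokker--Planck--Kolmogorov equation has
exactly one probability solution for every initial distribution. The pointwise dependence of
$\sigma$ on $u$ is essential: for every $\beta<1/2$ uniqueness fails for a nondegenerate
$\beta$-H\"older coefficient depending on the $L^2$-norm of $u$.

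\vskip .1in
Keywords: Fokker--Planck--Kolmogorov equation, superposition principle, stochastic heat equation,
uniqueness in law

\vskip .1in
AMS MSC 2020: 60H15; 35Q84; 35R15

\section{Introduction}

This paper is concerned with uniqueness in the Cauchy problem
\begin{equation}\label{fpk}
\partial_t\mu_t=L^{*}\mu_t,\quad \mu_0=\nu,
\end{equation}
for probability measures on a function space, where $L$ is the Kolmogorov operator of the
stochastic heat equation
\begin{equation}\label{she}
\partial_tu=\partial_x^2u+b(t,x,u)+\sqrt{A(t,x,u)}\,\dot W,\quad t\in[0,T],\ x\in\Sp .
\end{equation}
Here $\Sp$ is the circle $\T=\R/\mathbb{Z}$ or the line $\R$, the function $u$ takes values in
$\R^m$, and $\dot W$ is an $\R^m$-valued space-time white noise. The symmetric matrix $A(t,x,z)$
and the vector $b(t,x,z)$ are Borel functions on $[0,T]\times\Sp\times\R^m$, evaluated in
\eqref{she} at $z=u(t,x)$. We always assume that
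\begin{equation}\label{ell}
2\kappa^2\le A(t,x,z)\le\Lambda,\qquad |b(t,x,z)|\le b_0(x),\quad b_0\in L^2(\Sp),
\end{equation}
where $\kappa,\Lambda>0$ and numbers are identified with scalar matrices. On the circle this allows
every bounded Borel drift.

Put $w=1$ if $\Sp=\T$ and $w(x)=e^{-|x|}$ if $\Sp=\R$. The state space is
$H=L^2(\Sp,w^2dx;\R^m)$. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_p$ refer to the
spaces $L^p=L^p(\Sp;\R^m)$ without weight, and $P_t$ is the semigroup generated by
$\partial_x^2$. A {\it weak solution} to \eqref{she} is a predictable $H$-valued process $u_t$,
defined on some filtered probability space together with a cylindrical Wiener process $W$ in
$L^2$, such that for every $t$ almost surely
$$
u_t=P_tu_0+\int_0^tP_{t-s}\,b(s,\cdot,u_s)\,ds+\int_0^tP_{t-s}\sqrt{A(s,\cdot,u_s)}\,dW_s .
$$
Such a process has a version with continuous paths in $H$, see \cite{DZ}.

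We consider problem \eqref{fpk} for $\Sp=\T$. Let $\{e_i\}$ be a trigonometric orthonormal basis of
$H$, let $e_i''=-\lambda_ie_i$ and $y_i=\langle u,e_i\rangle$. For $F(u)=f(y_1,\dots,y_N)$ with
$f\in C_0^\infty(\R^N)$ set
$$
LF(t,u)=\sum_{i,j\le N}a^{ij}(t,u)\,\partial_i\partial_jf
+\sum_{i\le N}\bigl(b^i(t,u)-\lambda_iy_i\bigr)\partial_if,
$$
$$
a^{ij}(t,u)=\tfrac12\langle A(t,\cdot,u)e_i,e_j\rangle,\qquad
b^i(t,u)=\langle b(t,\cdot,u),e_i\rangle .
$$
The function $LF$ is bounded. A {\it probability solution} to \eqref{fpk} is a weakly continuous
family of Borel probability measures $\mu_t$ on $H$ such that
$$
\int_HF\,d\mu_t=\int_HF\,d\nu+\int_0^t\int_HLF\,d\mu_s\,ds
$$
for all such $F$ and all $t\in[0,T]$. No moments or densities are assumed.

In finite dimensions uniqueness for Fokker--Planck--Kolmogorov equations can be deduced from
uniqueness for martingale problems. The link is the superposition principle of Ambrosio \cite{A},
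Figalli \cite{F} and Trevisan \cite{Tr}. We use it in the following form, due to Bogachev,
R\"ockner and Shaposhnikov \cite{BRS}. Suppose that a weakly continuous family of probability
measures $\varrho_t$ on $\R^N$ solves the equation with a diffusion matrix $a$ and a drift $v$ that
are Borel and locally integrable with respect to $\varrho_t\,dt$, and that
\begin{equation}\label{brs}
\int_0^T\int_{\R^N}\frac{\|a(t,y)\|+|v(t,y)\cdot y|}{(1+|y|)^2}\,\varrho_t(dy)\,dt<\infty .
\end{equation}
Then $\varrho_t$ are the one-dimensional distributions of a solution to the martingale problem on
$C([0,T],\R^N)$. Hence, by the theorem of Stroock and Varadhan \cite{SV}, a bounded, continuous,
uniformly elliptic matrix $a$ and a bounded drift determine $\varrho_t$ uniquely. For measurable
$a$ the martingale problem can have several solutions \cite{N}.

The paper \cite{BRS} ends by naming two directions for further work: uniqueness for coefficients
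of low regularity, and equations in infinite dimensions. Little is known where the two meet. The
analytic uniqueness theorems in \cite{BDR10}, \cite{BDR11}, \cite{BDRS} concern constant diffusion
operators or involve conditions on derivatives of the coefficients or of their approximations.
Infinite-dimensional superposition principles are available \cite{AT}, \cite{D}, \cite{Tr14}, but
they only lead to the question of uniqueness in law for \eqref{she}. This question has remained
unanswered already for the scalar equation
\begin{equation}\label{scalar}
\partial_tu=\partial_x^2u+\sigma(u)\dot W
\end{equation}
with a nondegenerate H\"older continuous function $\sigma$.

Mytnik and Perkins \cite{MP} proved pathwise uniqueness for \eqref{scalar} when $\sigma$ is
H\"older continuous of order $\beta>3/4$. Mueller, Mytnik and Perkins \cite{MMP} showed that
uniqueness in law fails for the degenerate coefficient $\sigma(z)=|z|^\beta$ with $\beta<3/4$. For
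nondegenerate coefficients, Han \cite{H} obtained uniqueness in law in a general Hilbert space
setting, again for $\beta>3/4$. The results of Zambotti \cite{Z}, of Athreya, Bass, Gordina and
Perkins \cite{ABGP}, and of Bass and Perkins \cite{BP} allow smaller exponents. However, they
impose trace class, summability or smoothing conditions that exclude coefficients of the form
$\sigma(u(x))$. Duality arguments, as in \cite{My}, apply to special functions $\sigma$. We are not
aware of a uniqueness theorem for general nondegenerate $\sigma$ with any exponent $\beta\le3/4$.

We show that every positive exponent suffices. Our assumption is that
\begin{equation}\label{mod}
\|A(t,x,z)-A(t,x,z')\|\le\omega(|z-z'|),\qquad
\int_0^{1/2}\frac{\omega(r)\sqrt{\log(1/r)}}{r}\,dr<\infty,
\end{equation}
where $\omega$ is a nonnegative nondecreasing concave function on $[0,\infty)$. One can take
$\omega(r)=Cr^\beta$ with $0<\beta\le1$, or a function equal to $C|\log r|^{-\gamma}$ near zero
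with $\gamma>3/2$. No regularity in $t$ or $x$ is required.

\begin{theorem}\label{main}
Suppose that \eqref{ell} and \eqref{mod} hold, and let $\nu$ be a Borel probability measure on $H$.

{\rm (i)} On the circle and on the line, equation \eqref{she} has a weak solution with initial
distribution $\nu$, and all such solutions have the same law on $C([0,T],H)$.

{\rm (ii)} On the circle, problem \eqref{fpk} has exactly one probability solution. It consists of
the one-dimensional distributions of the law in {\rm (i)}.
\end{theorem}

Existence is classical, and the content of the theorem is uniqueness. It is proved in Section~3.

\begin{corollary}
If $\sigma$ is bounded, $\inf\sigma>0$, and $\sigma$ is H\"older continuous of some positive
order, then uniqueness in law holds for \eqref{scalar} on the circle and on the line.
\end{corollary}

For instance, this applies to $\sigma(z)=c+\min(|z|,1)^\beta$ for all $c>0$ and $\beta>0$. Thus the
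exponent $3/4$ plays no role for uniqueness in law once the noise is nondegenerate.

The theorem is not a special case of a general fact about H\"older coefficients on Hilbert spaces.
In Example~\ref{ex} we take any $\beta<1/2$ and construct a scalar coefficient $A(t,u)\in[1,2]$
that is $\beta$-H\"older in $u\in L^2$ and for which problem \eqref{fpk} has two probability
solutions. Any proof of Theorem~\ref{main} must therefore use that the coefficient at the point $x$
sees only the value $u(x)$.

\section{Auxiliary results}

Unless stated otherwise, $C$ denotes constants depending only on $m$, $\kappa$, $\Lambda$ and $T$.
The semigroup $P_t$ is strongly continuous on $H$, and for $0<t\le T$
\begin{equation}\label{heat}
\|P_t\|_{HS}^2\le Ct^{-1/2},\qquad \|P_t\varphi\|_2^2\le Ct^{-1/2}\|\varphi\|_1^2,
\end{equation}
where $\|\cdot\|_{HS}$ is the Hilbert--Schmidt norm of operators from $L^2$ to $H$.

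We begin with the superposition principle for \eqref{fpk}. The projection argument is that of
\cite{AT} and \cite{Tr14}. Condition \eqref{brs} lets us do without moment assumptions.

\begin{proposition}\label{sup}
Let $\Sp=\T$ and let \eqref{ell} hold. Every probability solution $\{\mu_t\}$ to \eqref{fpk}
consists of the one-dimensional distributions of a weak solution to \eqref{she}.
\end{proposition}

\begin{proof}
We identify $H$ with $l^2\subset\R^\infty$ and put $\mu=\mu_t\,dt$. Let $a_N^{ij}$ and $b^i_N$,
$i,j\le N$, be the conditional expectations of $a^{ij}$ and $b^i$ with respect to $\mu$, given
$(t,y_1,\dots,y_N)$. The projections of $\mu_t$ on $\R^N$ solve the equation with the operator
$L_N$ whose coefficients are $a_N^{ij}$ and $b_N^i-\lambda_iy_i$. The functions $a_N^{ij}$ and
$b_N^i$ are bounded uniformly in $N$, so \eqref{brs} holds. Let $\mathbb{P}_N$ be a representing
solution to the martingale problem, regarded as a measure on $C([0,T],\R^\infty)$.

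For fixed $i$ and $N\ge i$, the process $y_i(t)+\lambda_i\int_0^ty_i\,ds$ has a bounded drift, a
bounded diffusion coefficient and an initial law independent of $N$. Hence $\{\mathbb{P}_N\}$ is
tight. Let $\mathbb{P}$ be a limit point. Its one-dimensional distributions are $\mu_t$.

Let $F$ be a test function and let $\Psi$ be a bounded continuous function of $t$ and finitely many
coordinates. For large $N$ the function $L_NF-\Psi$ is a conditional expectation of $LF-\Psi$.
Therefore both quantities
$$
\E_{\mathbb{P}_N}\int_0^T|L_NF-\Psi|(t,y(t))\,dt,\qquad
\E_{\mathbb{P}}\int_0^T|LF-\Psi|(t,y(t))\,dt
$$
are at most $\|LF-\Psi\|_{L^1(\mu)}$, and this norm can be made arbitrarily small. So the
martingale property passes to the limit.

It follows that under $\mathbb{P}$ the processes
$M^i_t=y_i(t)-y_i(0)-\int_0^t(b^i-\lambda_iy_i)\,ds$ are martingales with brackets
$\int_0^t\langle\sqrt Ae_i,\sqrt Ae_j\rangle\,ds$. Here the coefficients are evaluated at
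$u_s=y(s)$, which belongs to $H$ almost surely for every $s$. By L\'evy's theorem the formula
$W_t(\varphi)=\sum_i\int_0^t\langle A^{-1/2}\varphi,e_i\rangle\,dM^i_s$ defines a cylindrical
Wiener process, and $dM^i=\langle\sqrt Ae_i,dW\rangle$. Solving the linear equation for each $y_i$,
we obtain the identity that defines a weak solution.
\end{proof}

Next we introduce approximating equations. From now on we also assume \eqref{mod}. Fix an integer
$n\ge8$ and put $\eps=1/n$. The intervals $[j\eps,(j+1)\eps)\subset\Sp$ are called {\it cells}. On
the circle all cells are called {\it active}, and on the line those contained in $[-n,n)$. Let
$\Pi\varphi$ be equal to the mean value of $\varphi$ on each active cell and to zero elsewhere. The
operators $\Pi$ have finite rank and are orthogonal projections in $L^2$. They are uniformly
bounded in $H$, and as $n\to\infty$ they converge strongly to the identity in $L^2$ and in $H$.

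Let $A_n$ be the convolution of $A$ in the variable $z$ with a smooth probability density supported
in the ball of radius $\eps$. Then $A_n$ satisfies \eqref{ell} and \eqref{mod}, and
$\|A_n-A\|\le\omega(\eps)$. Denote by $\mathcal{A}_n$ the class of functions obtained from $A_n$ by
partial freezing. That is, $B\in\mathcal{A}_n$ if there are a Borel set $S\subset[0,T]\times\Sp$
and a Borel function $\zeta$ such that
$$
B(t,x,z)=A_n(t,x,\zeta(t,x))\ \text{ on }S,\qquad B(t,x,z)=A_n(t,x,z)\ \text{ outside }S .
$$
Let $W^0,W^1$ be independent cylindrical Wiener processes in $L^2$. For $B\in\mathcal{A}_n$ and
$u\in H$ consider the equation
\begin{equation}\label{model}
X_s=P_{s-t}u+\kappa\int_t^sP_{s-r}\,dW^0_r
+\int_t^sP_{s-r}\,\Pi\sqrt{B(r,\cdot,\Pi X_r)-\kappa^2}\,dW^1_r .
\end{equation}
The coefficient of $dW^1$ is a Hilbert--Schmidt operator. It depends smoothly on finitely many
continuous linear functionals of $X_r$ and has bounded derivatives of all orders. Hence
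\eqref{model} has a unique strong solution $X^{t,u}$, which is a Markov process.

Fix $t_1\in(0,T]$ and a function
\begin{equation}\label{cyl}
F(u)=f(\langle u,\varphi_1\rangle,\dots,\langle u,\varphi_l\rangle),\quad
f\in C_b^\infty(\R^l),\ \varphi_i\in C_0^\infty(\Sp;\R^m),
\end{equation}
and set $U_B(t,u)=\E F(X^{t,u}_{t_1})$. Differentiating \eqref{model} with respect to $u$ and
applying Gronwall's inequality in the usual way (see \cite[Chapter~9]{DZ}), we find that
$U_B(t,\cdot)$ has bounded derivatives in $H$ of orders $1$, $2$ and $3$. The bounds depend on $n$,
but not on $t$ or $B$. By the Markov property $U_B$ is continuous in $t$. Approximation by
difference quotients then shows that $DU_B(t,u)\psi$ and $D^2U_B(t,u)(\psi,\psi')$ are jointly
continuous in all arguments.

For $x$ in an active cell $I$, define the symmetric $m\times m$ matrix $Q_B(t,u,x)$ by
$$
Q_B(t,u,x)\xi\cdot\xi=D^2U_B(t,u)(\eps^{-1}1_I\xi,\eps^{-1}1_I\xi),\quad \xi\in\R^m .
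$$
For other $x$ put $Q_B=0$. The next lemma is a form of It\^o's formula in which the terms coming
from $\partial_x^2$ and $W^0$ have cancelled.

\begin{lemma}\label{ito}
Let $W^0,W^1$ be independent cylindrical Wiener processes with respect to a filtration $(\F_s)$.
Let $g_s(x)$ be a bounded predictable matrix field, let $c\colon[t,t_1]\to H$ be a bounded
nonrandom Borel function, let $X_t$ be $\F_t$-measurable, and let
$$
X_s=P_{s-t}X_t+\int_t^sP_{s-r}c_r\,dr+\kappa\int_t^sP_{s-r}\,dW^0_r
+\int_t^sP_{s-r}\Pi g_r\,dW^1_r .
$$
Then, for every $B\in\mathcal{A}_n$,
\begin{multline*}
\E[F(X_{t_1})\,|\,\F_t]=U_B(t,X_t)+\E\biggl[\int_t^{t_1}DU_B(s,X_s)c_s\,ds\\
+\frac12\int_t^{t_1}\!\int_\Sp\tr\Bigl[\bigl(\kappa^2+g_sg_s^*-B(s,x,\Pi X_s)\bigr)
Q_B(s,X_s,x)\Bigr]dx\,ds\,\Big|\,\F_t\biggr].
\end{multline*}
\end{lemma}

\begin{proof}
Write $U=U_B$ and fix a bounded $\F_t$-measurable variable $\eta$. Divide $[t,t_1]$ into intervals
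$[s,s']$ of length $\tau$. Constants in this proof may depend on everything except $\tau$ and $s$.
Let $Y$ solve \eqref{model} on $[s,s']$ with $Y_s=X_s$. By the Markov property,
$$
\E\,\eta\,[U(s',X_{s'})-U(s,X_s)]=\E\,\eta\,[U(s',X_{s'})-U(s',Y_{s'})].
$$
Put $V=P_\tau X_s+\kappa\int_s^{s'}P_{s'-r}\,dW_r^0$. Then $X_{s'}=V+J+R$ and $Y_{s'}=V+R'$, where
$J=\int_s^{s'}P_{s'-r}c_r\,dr$ and $R,R'$ are stochastic integrals over $[s,s']$ with respect to
$W^1$. Since $\Pi$ has finite rank, $\E\|R\|_H^p+\E\|R'\|_H^p\le C_p\tau^{p/2}$ for $p\ge2$.

Expand $U(s',\cdot)$ at the point $V$. Each coordinate of $DU(s',V)$ is determined by $\F_s$ and
the increments of $W^0$. By the martingale representation theorem it is the sum of an
$\F_s$-measurable variable and a stochastic integral with respect to $W^0$. Therefore
$\E\,\eta\,DU(s',V)R=\E\,\eta\,DU(s',V)R'=0$, and the difference above equals
$$
\E\,\eta\Bigl[DU(s',V)J+\tfrac12D^2U(s',V)(R,R)-\tfrac12D^2U(s',V)(R',R')\Bigr]+O(\tau^{3/2}).
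$$
Replacing $V$ by $X_s$ in the second derivatives produces an error of at most
$C\tau\,(\E\min(1,\|V-X_s\|_H^2))^{1/2}$. The sum of these errors tends to zero with $\tau$,
because $X$ is continuous in probability. Integrals over different cells are orthogonal, so the
It\^o isometry gives
$$
\E\,\eta\,D^2U(s',X_s)(R,R)=\E\,\eta\int_s^{s'}\!\int_\Sp\tr\bigl[g_rg_r^*\,\widetilde Q(r,x)\bigr]dx\,dr .
$$
Here $\widetilde Q(r,x)$ is defined like $Q_B(s',X_s,x)$, with the directions
$P_{s'-r}(\eps^{-1}1_I\xi)$. The same formula holds for $R'$ with $B(r,x,\Pi Y_r)-\kappa^2$ in
place of $g_rg_r^*$.

Now sum over the intervals and write the result as an integral in $r$ over $[t,t_1]$. The
integrands are bounded. For fixed $r$, as $\tau\to0$, the variables $X_s$, $V$ and $Y_r$ tend to
$X_r$ in probability, and $P_{s'-r}$ tends strongly to the identity. Dominated convergence
completes the proof.
\end{proof}

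Let $\mathcal{D}$ be the set of Borel functions $\psi\colon\Sp\to\R^m$ that vanish outside one
cell and satisfy $|\psi|\le1/\eps$. The midpoint of this cell is denoted by $x_\psi$. Note that
$\|\psi\|_1\le1$. The last lemma shows that a bounded force can confine the heat flow of $\psi$ to
an almost parabolic region. It also estimates the force needed to remove $\psi$ completely by
time $s$.

\begin{lemma}\label{cone}
There is an absolute constant $s_1\in(0,1/e)$ with the following property. For every
$\psi\in\mathcal{D}$ there are functions $h,k$ on $[0,s_1]\times\Sp$ and an increasing family of
sets $K_r$, each a union of cells lying within distance $1$ of $x_\psi$, such that

{\rm (i)} $h(r)$ and $k(r)$ vanish outside $K_r$, $\|h(r)\|_1\le1$, $|k|\le C$, and
\begin{equation}\label{hk}
h(r)=P_r\psi-\kappa\int_0^rP_{r-\rho}k(\rho)\,d\rho ;
\end{equation}

{\rm (ii)} for $0<s\le s_1$ the function $h^s(r)=(1-r/s)h(r)$ satisfies \eqref{hk} on $[0,s]$ with
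a function $k^s$ in place of $k$, and
$$
1+\int_0^s\|k^s(r)\|_2^2\,dr\le\Theta(s):=\frac{C}{s(\eps+\sqrt s)};
$$

{\rm (iii)} the length of $K_s$ satisfies $\Theta(s)\,|K_s|\le Cs^{-1}\sqrt{\log(1/s)}$.
\end{lemma}

\begin{proof}
We may assume that $x_\psi=0$. Regard $\psi$ as a function on $\R$ and let $q(r)=p_r*\psi$, where
$p_r(x)=(4\pi r)^{-1/2}e^{-x^2/4r}$. Put
$$
d(r)=4\sqrt{r\log(1/r)},\qquad \ell(r)=\eps+d(r),
$$
and choose $s_1<1/e$ with $d(s_1)<1/8$. Take a smooth function $0\le\chi\le1$ that equals $1$ on
$[-1,1]$ and vanishes outside $(-2,2)$. Set $\chi_r(x)=\chi(x/\ell(r))$ and $h(r)=\chi_rq(r)$.
Since $2\ell<1/2$, we can regard $h(r)$ as a function on $\Sp$. Let $K_r$ be the union of the cells
that meet $[-2\ell(r),2\ell(r)]$.

We have $\|h(r)\|_1\le1$, and $h(r)\to\psi$ in $L^2$ as $r\to0$. Hence \eqref{hk} holds with
$$
\kappa k=\partial_x^2h-\partial_rh=(\chi_r''-\partial_r\chi_r)\,q+2\chi_r'\,\partial_xq .
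$$
This function vanishes unless $\ell(r)\le|x|\le2\ell(r)$. Such points $x$ are at distance at least
$d(r)$ from the support of $\psi$. Since
$p_r(x)+\sqrt r\,|p_r'(x)|\le Cr^{-1/2}e^{-x^2/8r}$ and $e^{-d(r)^2/8r}=r^2$, at these points
$|q|\le Cr^{3/2}$ and $|\partial_xq|\le Cr$. Moreover, $\ell\ge\sqrt r$ and
$0\le\ell'/\ell\le1/(2r)$. Thus $|\chi_r''|+|\partial_r\chi_r|\le C/r$ and
$|\chi_r'|\le C/\sqrt r$, which gives $|k|\le C$ and proves (i).

For $h^s$ the force is $k^s=(1-r/s)k+h/(\kappa s)$. We have
$\|h(r)\|_2^2\le\|q(r)\|_1\|q(r)\|_\infty\le\min(\eps^{-1},r^{-1/2})$, whence
$\int_0^s\|h(r)\|_2^2\,dr\le4s/(\eps+\sqrt s)$. This proves (ii). Finally,
$|K_s|\le4\ell(s)+2\eps\le C(\eps+\sqrt s)\sqrt{\log(1/s)}$, which is (iii).
\end{proof}

\section{Proof of the main result}

We argue by duality with approximating backward equations, as in \cite{BDR11} and \cite{BDRS}. By
Lemma~\ref{ito}, what is needed is a bound for the matrices $Q_B$ that does not depend on $n$. For
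smooth coefficients, bounds on the second derivative of the solution to the Kolmogorov equation
were obtained by Br\'ehier and Debussche \cite{BD}. Ours may involve only the modulus $\omega$.

Several of the tools are familiar. Coefficients are frozen as in \cite{SV}, and as in \cite{FP}
the frozen equation is used only for a short time. A constant part of the noise is split off as in
\cite{PW}. Derivatives are moved onto a Cameron--Martin density as in Bismut's method \cite{Bis}.

The new point is where the coefficient is frozen. Two derivatives in the direction of a unit mass
at $x$ cost a factor $s^{-3/2}$ after time $s$. If $A$ is frozen on all of $\Sp$, the error made
by freezing is of order $\omega(s^{1/4})$, and the product is not integrable at $s=0$ even for
Lipschitz $A$. We freeze $A$ only on the sets $K_s$, whose length is about $\sqrt s$, and keep the
nonlinear equation elsewhere. The Cameron--Martin formula still applies exactly, because the shift
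never leaves $K_s$ and the coefficient is local. The error gains the factor $|K_s|$, and up to a
logarithm the product becomes $\omega(s^{1/4})/s$.

\begin{proof}[Proof of Theorem \ref{main}]
Let $s_0\in(0,s_1]$ be a number to be chosen. Fix $n$, $t_1$ and a function $F$ of the form
\eqref{cyl}, and set
$$
M=\sup\frac{|DU_B(t,u)\psi|+|D^2U_B(t,u)(\psi,\psi)|}{w(x_\psi)} .
$$
The supremum is taken over all $B\in\mathcal{A}_n$, $u\in H$, $\psi\in\mathcal{D}$ and
$t\in[0,t_1]$ with $t_1-t\le s_0$. It is finite, since the derivatives of $U_B$ are bounded in $H$
and $\|\psi\|_H\le C\eps^{-1/2}w(x_\psi)$. For these $t$ we have
\begin{equation}\label{Q}
\|Q_B(t,u,x)\|\le CMw(x).
\end{equation}
In Steps I and II we show that there is $s_0$, independent of $n$, $t_1$ and $F$, such that
\begin{equation}\label{key}
M\le C_F .
\end{equation}
Here and below $C_F$ denotes constants that may depend on $F$, but not on $n$.

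\vskip .1in
{\bf I. Freezing in a parabolic region.}

Fix $B$, $u$, $\psi$ and $t$ as in the definition of $M$, and put $w_0=w(x_\psi)$. The case $t=t_1$
is immediate, so let $t<t_1$. We count time from $t$, so that $t=0$ and $0<t_1\le s_0$. Take $h$,
$k$, $k^s$ and $K_r$ from Lemma~\ref{cone} and define
$$
\bar B(r,x,z)=\begin{cases}B(r,x,\Pi P_ru(x)),& x\in K_r,\\ B(r,x,z),& x\notin K_r.\end{cases}
$$
Then $\bar B\in\mathcal{A}_n$. For $\theta\in\R$ let $X^\theta$ be the solution to \eqref{model}
with the coefficient $\bar B$ and the initial value $u+\theta\psi$, and write $X=X^0$. Note that
$\bar B$ does not depend on $\theta$.

The function $\Pi h(r)$ vanishes outside $K_r$, and on $K_r$ the coefficient $\bar B$ does not
depend on $z$. Consequently,
$$
\bar B\bigl(r,\cdot,\Pi(v+\theta h(r))\bigr)=\bar B(r,\cdot,\Pi v)\quad\text{for all }v\in H .
$$
By \eqref{hk}, the process $Y^\theta=X^\theta-\theta h$ therefore solves the same equation as $X$,
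with the same initial value $u$, but with $dW^0$ replaced by $dW^0+\theta k\,dr$. The same is true
on $[0,s]$ for $h^s$ and $k^s$, and $h^s(s)=0$. For $\phi\in L^2([0,t_1],L^2)$ with norm
$\|\phi\|$ put
$$
\Ex(\phi)=\exp\Bigl(\int_0^{t_1}\langle\phi,dW^0\rangle-\tfrac12\|\phi\|^2\Bigr),
$$
and extend $k^s$ by zero for $r>s$. The Cameron--Martin theorem and uniqueness for \eqref{model}
show that, for every bounded Borel function $\Gamma$ on $H$ and $0<s\le t_1$,
\begin{equation}\label{cm}
\E\,\Gamma(Y_s^\theta)=\E[\Gamma(X_s)\Ex(\theta k)],\qquad
\E\,\Gamma(X_s^\theta)=\E[\Gamma(X_s)\Ex(\theta k^s)] .
\end{equation}

Now apply Lemma~\ref{ito} to the process $X^\theta$ and the function $U_B$ of the original
coefficient $B$. Since $B=\bar B$ outside $K_s$, we obtain
\begin{equation}\label{duh}
U_B(0,u+\theta\psi)=\Phi(\theta)+\int_0^{t_1}\gamma_s(\theta)\,ds,
\end{equation}
where $\Phi(\theta)=\E F(X_{t_1}^\theta)$, $\gamma_s(\theta)=\E\,\Gamma_s(X_s^\theta)$ and
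$$
\Gamma_s(v)=\frac12\int_{K_s}\tr\Bigl[\bigl(B(s,x,\Pi v(x))-B(s,x,\Pi P_su(x))\bigr)Q_B(s,v,x)\Bigr]dx .
$$

\vskip .1in
{\bf II. The estimate independent of $n$.}

We first differentiate $\Phi$. By \eqref{cm}, $\Phi=\Phi_1+\Phi_2$, where
$$
\Phi_1(\theta)=\E\bigl[\bigl(F(X_{t_1}+\theta h(t_1))-F(X_{t_1})\bigr)\Ex(\theta k)\bigr],
\qquad \Phi_2(\theta)=\E F(Y_{t_1}^\theta).
$$
The functions $\varphi_i$ in \eqref{cyl} have compact supports. So Lemma~\ref{cone}(i) gives
$|\langle h(t_1),\varphi_i\rangle|\le C_Fw_0$ and $\|k\|\le C$. Hence
$|\Phi_1'(0)|+|\Phi_1''(0)|\le C_Fw_0$.

For $\Phi_2$ we apply Lemma~\ref{ito} to the process $Y^\theta$ and the function $U_{\bar B}$, with
$c=\theta\kappa k$. The trace term vanishes, and by \eqref{cm}
$$
\Phi_2(\theta)=U_{\bar B}(0,u)+\theta\kappa\int_0^{t_1}
\E\bigl[DU_{\bar B}(r,X_r)k(r)\ \Ex(\theta k)\bigr]dr .
$$
The function $k(r)$ is a sum of at most $2/\eps$ functions of the form $C\eps\psi'$, where
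$\psi'\in\mathcal{D}$ and $x_{\psi'}$ is within distance $1$ of $x_\psi$. Since
$\bar B\in\mathcal{A}_n$, it follows that $|DU_{\bar B}(r,X_r)k(r)|\le CMw_0$. Thus
\begin{equation}\label{phi}
|\Phi'(0)|+|\Phi''(0)|\le(C_F+Cs_0M)\,w_0 .
\end{equation}

We turn to $\gamma_s$. For $x$ in an active cell $I$, the vector $\Pi(X_s^\theta-P_su)(x)$ is the
sum of $\theta\,\Pi P_s\psi(x)$ and two stochastic integrals. The first term is at most
$|\theta|/\eps$ in absolute value. By \eqref{heat}, the second moments of the integrals do not
exceed
$$
C\int_0^s\|P_r(\eps^{-1}1_I)\|_2^2\,dr\le C\sqrt s .
$$
Concavity gives $\omega(\rho)\le(1+\rho/\delta)\omega(\delta)$ for all $\rho\ge0$ and $\delta>0$.
We take $\delta=s^{1/4}+|\theta|/\eps$ and use \eqref{mod}, \eqref{Q} and Minkowski's inequality.
This yields
\begin{equation}\label{gam}
\bigl(\E\,\Gamma_s(X_s^\theta)^2\bigr)^{1/2}\le CMw_0\,|K_s|\,\omega\bigl(s^{1/4}+|\theta|/\eps\bigr).
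\end{equation}

Let $\theta\ne0$, and suppose first that $\theta^2\Theta(s)\le1$. Then $a=\theta^2\|k^s\|^2\le1$, so
$$
\E(\Ex(\theta k^s)-1)^2=e^a-1\le2a,
$$
$$
\E(\Ex(\theta k^s)+\Ex(-\theta k^s)-2)^2=4(\cosh a-1)\le4a^2 .
$$
By \eqref{cm} we have $\gamma_s(\theta)=\E[\Gamma_s(X_s)\Ex(\theta k^s)]$. We apply the
Cauchy--Schwarz inequality, estimate \eqref{gam} with $\theta=0$, and Lemma~\ref{cone}(ii),~(iii):
\begin{multline*}
\frac{|\gamma_s(\theta)-\gamma_s(0)|}{|\theta|}
+\frac{|\gamma_s(\theta)+\gamma_s(-\theta)-2\gamma_s(0)|}{\theta^2}\\
\le CMw_0\,\Theta(s)|K_s|\,\omega(s^{1/4})
\le CMw_0\,\frac{\omega(s^{1/4})\sqrt{\log(1/s)}}{s}.
\end{multline*}
The remaining values of $s$ satisfy $s\le C\theta^2/\eps$. By \eqref{gam}, on this interval
$\gamma_s(\pm\theta)$ and $\gamma_s(0)$ tend to zero uniformly as $\theta\to0$, with $n$ fixed. So
these values of $s$ contribute $o(\theta^2)$ to the integral in \eqref{duh}.

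Take the first and second difference quotients of \eqref{duh} at zero, let $\theta\to0$, and use
\eqref{phi}. After dividing by $w_0$ and taking the supremum, we arrive at
$$
M\le C_F+CM\biggl(s_0+\int_0^{s_0}\frac{\omega(s^{1/4})\sqrt{\log(1/s)}}{s}\,ds\biggr).
$$
The integral converges by \eqref{mod} and the substitution $r=s^{1/4}$. Choose $s_0$ so small that
the coefficient of $M$ on the right is at most $1/2$. Since $M$ is finite, \eqref{key} follows.

\vskip .1in
{\bf III. Uniqueness in law for $b=0$.}

Let $u$ be a weak solution to \eqref{she} with $b=0$. Put $\sigma_s(x)=\sqrt{A(s,x,u_s(x))}$ and
$g=\sqrt{\sigma^2-\kappa^2}$. These symmetric matrices commute. Enlarge the probability space and
the filtration by an independent cylindrical Wiener process $W'$, and set
$$
dW^0=\kappa\sigma^{-1}dW+g\sigma^{-1}dW',\qquad dW^1=g\sigma^{-1}dW-\kappa\sigma^{-1}dW' .
$$
This transformation is orthogonal. Hence $W^0$ and $W^1$ are independent cylindrical Wiener
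processes, and $\sigma\,dW=\kappa\,dW^0+g\,dW^1$.

Let $0\le t<t_1\le T$ with $t_1-t\le s_0$, and for $s\in[t,t_1]$ define
$$
X^n_s=P_{s-t}u_t+\kappa\int_t^sP_{s-r}\,dW^0_r+\int_t^sP_{s-r}\Pi g_r\,dW^1_r .
$$
By \eqref{heat} and dominated convergence,
$$
\E\|X_s^n-u_s\|_H^2\le\Lambda\int_0^T\|P_r(1-\Pi)\|_{HS}^2\,dr\to0\quad\text{as }n\to\infty .
$$
Therefore $X^n_s$ and $\Pi X_s^n$ both tend to $u_s$ in $H$ in probability. Lemma~\ref{ito} with
$B=A_n$, together with \eqref{Q} and \eqref{key}, gives
\begin{multline}\label{err}
\E\,\bigl|\E[F(X^n_{t_1})\,|\,\F_t]-U_{A_n}(t,u_t)\bigr|\\
\le C_F\,\E\int_t^{t_1}\!\int_\Sp
\bigl\|\sigma_s(x)^2-A_n(s,x,\Pi X_s^n(x))\bigr\|\,w(x)\,dx\,ds .
\end{multline}
The norm in the integrand is at most $\Lambda$. It is also at most
$\omega(\eps)+\omega(|u_s(x)-\Pi X_s^n(x)|)$, and the measure $w\,dx$ is finite. So the right-hand
side tends to zero, and
\begin{equation}\label{lim}
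\E[F(u_{t_1})\,|\,\F_t]=\lim_{n\to\infty}U_{A_n}(t,u_t)\quad\text{in }L^1 .
\end{equation}

The functions $U_{A_n}$ do not depend on the solution. Let $0=\tau_0<\tau_1<\dots<\tau_J$ be a
grid with steps at most $s_0$. Suppose that the law of $(u_{\tau_0},\dots,u_{\tau_j})$ is
determined by $\nu$. By \eqref{lim}, so is
$\E[\eta(u_{\tau_0},\dots,u_{\tau_j})F(u_{\tau_{j+1}})]$ for every bounded Borel function $\eta$.
The functions \eqref{cyl} separate finite measures on $H$. By induction, all finite-dimensional
distributions of $u$ are determined by $\nu$.

\vskip .1in
{\bf IV. The drift, existence, and the equation for measures.}

Let $u$ be a weak solution with a drift $b$ on a probability space with measure $\mathbb{P}$. By
\eqref{ell}, the process $v_s=\sigma_s^{-1}b(s,\cdot,u_s)$ is bounded in $L^2$. By Girsanov's
theorem there is an equivalent measure $\widetilde{\mathbb{P}}$, equal to $\mathbb{P}$ on $\F_0$,
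under which $\widetilde W=W+\int v\,ds$ is a cylindrical Wiener process and $u$ solves the equation
without drift. By Step~III, the law of $u$ under $\widetilde{\mathbb{P}}$ is determined by $\nu$.
The process $\widetilde W$ is recovered from $u$, because $\sigma$ is invertible and
$$
\int_0^t\langle\sigma_s\varphi,d\widetilde W_s\rangle
=\langle u_t-u_0,\varphi\rangle-\int_0^t\langle u_s,\varphi''\rangle\,ds,
\quad\varphi\in C_0^\infty(\Sp;\R^m).
$$
Hence $\nu$ determines the joint law under $\widetilde{\mathbb{P}}$ of $u$ and the density
$$
\frac{d\mathbb{P}}{d\widetilde{\mathbb{P}}}
=\exp\Bigl(\int_0^T\langle v_s,d\widetilde W_s\rangle-\frac12\int_0^T\|v_s\|_2^2\,ds\Bigr),
$$
and so it determines the law of $u$ under $\mathbb{P}$.

Existence follows from the standard compactness argument, cf.\ \cite{GG}, \cite{Sh}. For $b=0$,
equation \eqref{she} with the Lipschitz coefficient $A_n$ has a solution. The stochastic integrands
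are uniformly bounded, so the laws of these solutions are tight on $C([0,T],H)$. Since $A_n\to A$
uniformly and $A$ is continuous in $z$, every limit point solves the martingale problem for $A$ and
is thus the law of a weak solution. Girsanov's theorem adds the drift. This proves (i).

On the circle, It\^o's formula shows that the one-dimensional distributions of a weak solution
satisfy \eqref{fpk}. By Proposition~\ref{sup}, every probability solution to \eqref{fpk} arises in
this way. So (ii) follows from (i).
\end{proof}

\begin{remark}
Let $b=0$. Formula \eqref{lim} shows that the solution is a Markov process. The proof also gives a
stability estimate. Let $\widetilde u$ solve the equation in which $A(s,x,u)$ is replaced by an
arbitrary predictable field of symmetric matrices $\widetilde A_s(x)$ with
$2\kappa^2\le\widetilde A\le\Lambda$, and let $\widetilde u_0$ and $u_0$ have the same law.
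Inequality \eqref{err} remains valid for $\widetilde u$ with $\sigma^2=\widetilde A$. Hence, for
$t\le s_0$ and $F$ of the form \eqref{cyl},
$$
|\E F(\widetilde u_t)-\E F(u_t)|\le C_F\,\E\int_0^t\!\int_\Sp
\|\widetilde A_s(x)-A(s,x,\widetilde u_s(x))\|\,w(x)\,dx\,ds .
$$
\end{remark}

We now show that the theorem fails for coefficients that depend on $u$ nonlocally.

\begin{example}\label{ex}
Let $\Sp=\T$, $m=1$, $T=1$ and $0<\beta<1/2$. We construct a function $A(t,u)$ on $[0,1]\times L^2$
with
$$
1\le A\le2,\qquad |A(t,u)-A(t,v)|\le C\|u-v\|_2^\beta ,
$$
for which the equation
\begin{equation}\label{nonloc}
\partial_tu=\partial_x^2u+\sqrt{A(t,u_t)}\,\dot W,\qquad u_0=0,
\end{equation}
has two solutions with different one-dimensional distributions. By It\^o's formula, problem
\eqref{fpk} with $a^{ij}=\frac12A\delta_{ij}$, $b^i=0$ and $\nu=\delta_0$ then has two probability
solutions. Constants here may depend on $\beta$.

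Put $\alpha=\beta/(4-4\beta)$, so that $\alpha<1/4$ and $\beta(\alpha+1/4)=\alpha$. For $j=0,1$ set
$$
Z^j_t=\int_0^tP_{t-s}\sqrt{1+js^\alpha}\,dW_s,\qquad \rho_j(t)^2=\E\|Z_t^j\|_2^2 .
$$
Since $\|P_r\|_{HS}^2\asymp r^{-1/2}$, we have $\rho_j^2\asymp t^{1/2}$ and
$\rho_1^2-\rho_0^2\asymp t^{\alpha+1/2}$. Hence
$\Delta(t):=\rho_1(t)-\rho_0(t)\asymp t^{\alpha+1/4}$.

The covariance operator of $Z^j_t$ has norm at most $2t$. By Gaussian concentration, for every
$\delta>0$ the probability that $|\|Z_t^j\|_2-\rho_j(t)|>t^{1/2-\delta}$ is at most
$2\exp(-t^{-2\delta}/16)$ when $t$ is small. Apply the Borel--Cantelli lemma at the points $t=1/l$,
$l\in\mathbb{N}$. The distance between neighbouring points is of order $t^2$. The paths of $Z^j$
in $L^2$ and the functions $\rho_j$ are H\"older continuous of every order less than $1/4$. It
follows that almost surely $\|Z_t^j\|_2-\rho_j(t)=O(t^{1/2-\delta})$ as $t\to0$, for every
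$\delta>0$. In particular, this difference is $o(\Delta(t))$. So the stopping times
$$
\tau_j=\inf\{t>0\colon|\|Z_t^j\|_2-\rho_j(t)|\ge\Delta(t)/3\}\wedge1
$$
are positive almost surely.

Take a Lipschitz function $0\le\zeta\le1$ that equals $0$ on $(-\infty,1/3]$ and $1$ on
$[2/3,\infty)$. Set $A(0,u)=1$ and
$$
A(t,u)=1+t^\alpha\zeta\Bigl(\frac{\|u\|_2-\rho_0(t)}{\Delta(t)}\Bigr),\quad t>0 .
$$
Then
$|A(t,u)-A(t,v)|\le t^\alpha\min(1,Ct^{-\alpha-1/4}\|u-v\|_2)\le C\|u-v\|_2^\beta$.
For $t\le\tau_j$ we have $A(t,Z^j_t)=1+jt^\alpha$, so $Z^j$ solves \eqref{nonloc} up to time
$\tau_j$. On every interval $[\delta,1]$ the coefficient is Lipschitz in $u$. Hence each of these
two solutions extends from $\tau_j$ to a solution $u^j$ on $[0,1]$. As $t\to0$, the probability of
the event $\|u^j_t\|_2<\rho_0(t)+\Delta(t)/2$ tends to $1$ for $j=0$ and to $0$ for $j=1$. So the
laws of $u_t^0$ and $u_t^1$ differ for all small $t>0$.
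\end{example}

\begin{remark}
The integral condition in \eqref{mod} is used only at the end of Step~II. We do not know whether
uniform continuity of $A$ in $z$ is enough, as it is in finite dimensions. Our argument also says
nothing about pathwise uniqueness for \eqref{scalar} with a nondegenerate coefficient of H\"older
order at most $3/4$.
\end{remark}

\end{document}
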